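\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\swapnumbers

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\supp}{supp}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}

\begin{document}
\title[Soergel's conjecture for nonlinear groups]
{An analogue of Soergel's conjecture \\ for nonlinear real simple groups}
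\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  For the nonlinear double cover of any real simple group, we prove that
  each block of genuine Harish-Chandra modules with regular infinitesimal
  character is equivalent to the category of nilpotent modules over the
  extension algebra of a block of twisted equivariant perverse sheaves on
  a dual flag variety. This is an analogue of a conjecture of Soergel for
  linear groups. At half-integral infinitesimal characters it gives
  Vogan's duality of character multiplicities for all these groups.
\end{abstract}

\maketitle

\section*{Introduction}
Let $G_0$ be a connected semisimple Lie group with finite center. If $G_0$
is compact, its category of representations is semisimple, and a list of
the irreducible representations describes it completely. In general,
Harish-Chandra modules $U$ and $U'$ have nontrivial extensions. Huang,
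Mili\v ci\'c and Sun \cite{hms} proved that the homological pairing
$$
\sum_p (-1)^p \dim \Ext^p_{(\fg,K)}(U,U')
$$
equals the elliptic pairing of the characters. Their theorem does not
require $G_0$ to be linear. However, the alternating sum retains little of
the extensions; it vanishes identically if $G_0$ has no compact Cartan
subgroup. One would like to describe the category itself.

For linear groups, Soergel proposed such a description \cite{so01}. Vogan
attached to each block of representations a dual block of equivariant
perverse sheaves on a flag variety, and showed that their stalks give the
composition factors of standard modules \cite{ic4}, \cite{abv}. Soergel
conjectured that the block is equivalent to the category of nilpotent
modules over the extension algebra of these sheaves. The case of complex
groups goes back to \cite{so90}. Bezrukavnikov and Vilonen proved the
conjecture for quasi-split groups and regular integral infinitesimal
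characters \cite{bv}, and Ionov and Yun gave a second proof \cite{iy}.

For nonlinear groups, the results in the literature are on the level of
characters. Analogues of Vogan's duality were established by Renard and
Trapa for metaplectic groups and for covers of general linear groups
\cite{rt1}, \cite{rt2}, by Adams and Trapa for simply laced groups
\cite{at}, and by Crofts in type $B$ \cite{crofts}.

In this paper we describe the category for the nonlinear double cover of
every real simple group. Let $\lambda$ be a regular infinitesimal
character. Call a root \emph{metaplectic} if it is long or if the group is
of type $G_2$. The integral roots and the half-integral metaplectic roots
form a root system $\Psi$. To each genuine block we attach a group
$\check G$ with root system $\Psi$, a cover $\check K$ of a symmetric
subgroup, and a block of $\check K$-equivariant perverse sheaves on the
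flag variety of $\check G$, twisted by $\lambda$. Let $\mathcal L$ be the
sum of the simple sheaves in this block. Our main result, Theorem
\ref{main}, identifies the block of Harish-Chandra modules with the
category of nilpotent modules over $\Ext^\bullet(\mathcal L,\mathcal L)$.
This determines each term of the homological pairing. When $\Psi$ contains
all roots, we deduce Vogan's duality (Theorem \ref{vogan}). For $F_4$ and
$G_2$ even this consequence seems to be new. We do not treat singular
infinitesimal characters, or the covers of higher degree of Hermitian
groups.

The double cover of $\mathrm{SL}(2,\RR)$ shows what changes in the
nonlinear case. For $\lambda=\frac12$ there are no integral roots, and
hence no wall-crossing functors, but the principal series are reducible. A
block has two irreducible modules. Their projective covers are two
deformed principal series, and the product of the intertwining operators
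between them has a simple zero. On the dual side there are a skyscraper
sheaf and a twisted sheaf on $\mathbb P^1$, and the product of the maps
between them is an Euler class.

The proof shows that such orders of vanishing determine everything.
Soergel bimodules for the integral Weyl group act on projective
Harish-Chandra modules \cite{so92}, and by the work of Lusztig and Yun on
twisted sheaves \cite{ly}. Section \ref{series} extracts a finite group
and a set of integers from the Plancherel density. Section \ref{abstract}
proves that a category with an action of Soergel bimodules which satisfies
four axioms is determined by these data. Sections \ref{projective} and
\ref{sheaves} check the axioms on the two sides, and Section \ref{dual}
constructs the dual pair. In contrast to \cite{bv} and \cite{iy}, we do
not embed the two sides in a category of bimodules, and $G_0$ need not be
quasi-split.

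Comparison of deformed categories in codimension one is the method of
Andersen, Jantzen and Soergel \cite{ajs}; it is used for real groups in
\cite{iy}. The description of a module category by an algebra follows
Ostrik \cite{ostrik}, and Lemma \ref{domain} is modeled on an argument of
Lepowsky \cite{lep}. That the dual of a nonlinear group should again be
nonlinear is a discovery of \cite{rt1} and \cite{at}.

\section{Genuine principal series}
\label{series}
\subsection{Nonlinear double covers}
\label{covers}
Let $G(\RR)$ be a real form of a simply connected simple complex group
with Lie algebra $\fg$. Assume that its fundamental group is nontrivial,
and let $G_0$ be its connected double cover. Let $\theta$ be a Cartan
involution, and $K$ the complexification of the corresponding maximal
compact subgroup of $G_0$. A representation is \emph{genuine} if the
nontrivial element of the kernel of the cover acts by $-1$.

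A real or noncompact imaginary root $\beta$ gives a homomorphism
$\mathrm{SL}(2,\RR)\to G(\RR)$. By \cite{adams}, the cover is nontrivial
over it if and only if $\beta$ is metaplectic, and a real form has a
nonlinear cover if and only if it has such a root. Here all roots of a
simply laced system are long. If $\fg$ is not simply laced, then $G(\RR)$
is split of type $C_n$, $F_4$ or $G_2$, or is $\mathrm{Spin}(p,q)$ with
$p+q$ odd and $p>q\ge2$. For real $\beta$, let $m_\beta\in G_0$ be the
endpoint of the lifted path of rotations through the angles from $0$ to
$\pi$. In a genuine representation, $m_\beta^2$ acts by $-1$ if $\beta$ is
metaplectic, and by $1$ otherwise.

Let $H_0$ be a maximally split $\theta$-stable Cartan subgroup. It need
not be abelian. Let $V$ be its complexified Lie algebra. We identify $V$
with its dual by the invariant form for which long roots have square length
$2$. Let $\fa\subset V$ be the $(-1)$-eigenspace of $\theta$, let $\Phi$ be
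the root system, and let $\Phi_M$ be the set of imaginary roots. Recall
that $\beta+\theta\beta$ is never a root \cite{araki}. Fix positive roots
$\Phi_M^+$, with half sum $\rho_M$. We identify the little Weyl group
$W_\fa$ with the group of elements of the Weyl group of $\Phi$ which
commute with $\theta$ and preserve $\Phi_M^+$.

A \emph{wall} is a hyperplane in $\fa$ on which a root outside $\Phi_M$
vanishes. We denote a wall and a linear form defining it by the same
letter $\alpha$, and the reflection in it by $s_\alpha\in W_\fa$. The walls
divide the real form of $\fa$ into \emph{chambers}. For a chamber $c$, let
$\Phi^+(c)$ consist of $\Phi_M^+$ and the roots positive on $c$.

\subsection{Parameters}
Fix an irreducible genuine representation $\gamma$ of $H_0$ with
differential $\lambda-\rho_M$, where $\lambda$ is regular and dominant for
$\Phi_M^+$. If $\kappa-\lambda$ is in the weight lattice, put
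$\gamma[\kappa]=\gamma\otimes e^{\kappa-\lambda}$. If $\kappa$ is also
strictly dominant for $\Phi_M^+$, then $\gamma[\kappa]$ is the highest
weight space of an irreducible representation of the centralizer of $\fa$.
Normalized induction from the minimal parabolic subgroup defined by $c$
gives a principal series module $\bar I_c(\kappa)$.

Let $\Delta$ be the set of integral roots for $\lambda$, and $\Delta^+$ the
set of those which are positive on $\lambda$. Let $W$ be the Weyl group of
$\Delta$, and $\beta_s$ the root of a simple reflection $s\in W$. Put
$$
W^M=\{x\in W\mid x\Phi_M^+\subset\Delta^+\},\qquad
\Gamma=\{g\in W\cap W_\fa\mid g\gamma\cong\gamma[g\lambda]\}.
$$
Let $x_c\in W^M$ be the element which carries $\Phi^+(c)\cap\Delta$ to
$\Delta^+$.

\subsection{Plancherel density}
\label{density}
Let $c$ and $c'$ be adjacent chambers with common wall $\alpha$. The roots
vanishing on the wall form the root system $\Phi_\alpha$ of a Levi subgroup
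of semisimple real rank one. The product of the standard intertwining
operators between $\bar I_c(\kappa)$ and $\bar I_{c'}(\kappa)$ is the
reciprocal of the Plancherel density of this subgroup. Up to a constant,
this density is
\begin{equation}
\label{planch}
\eta=\eta_0\prod_{\beta}\langle\kappa,\beta^\vee\rangle ,
\end{equation}
where $\beta$ runs over the roots in $\Phi_\alpha$ which are positive on
$c$ \cite{hc}. Here $\eta_0=1$ if $\Phi_\alpha$ has no real root. If
$\pm\beta$ are its real roots, then
$$
\eta_0=\frac{\sin\pi z}{\cos\pi z+e},\qquad
z=\langle\kappa,\beta^\vee\rangle,\qquad
e=\pm\tfrac12\left(\gamma[\kappa](m_\beta)+\gamma[\kappa](m_\beta)^{-1}\right).
$$
The sign depends only on the type of the Levi subgroup, and is positive
for split groups.

Let $p(\alpha)\in\{-1,0,1\}$ be the order of the pole of $\eta_0$ at the
given value of $z$. It is the same for all $\gamma[\kappa]$. For
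metaplectic $\beta$ we have $\eta_0=\tan\pi z$. Hence $p(\alpha)=-1$ for
$z\in\ZZ$, and $p(\alpha)=1$ for $z\in\frac12+\ZZ$. Let $\ell(\alpha)$ be
the number of integral roots in the product \eqref{planch}, and put
$$
k(\alpha)=\ell(\alpha)+p(\alpha).
$$

There are three types of walls.
\begin{enumerate}
\item[(a)] $\Phi_\alpha$ contains an integral real root.
\item[(b)] $\Phi_\alpha$ contains no real root, and $\ell(\alpha)>0$. Then
  the noncompact simple factor of the Levi subgroup is
  $\mathfrak{so}(2n+1,1)$, and all its roots are integral.
\item[(c)] All other walls.
\end{enumerate}
We have $s_\alpha\in W$ in types (a) and (b), and $s_\alpha\notin W$ in
type (c). We call a wall \emph{rigid} if it has type (b) or
$p(\alpha)=-1$. Let $\Gamma_0$ be the group generated by the reflections
in rigid walls.

\subsection{A factorization}
\label{factor}
With the same $c$, $c'$ and $\alpha$, choose a $\theta$-fixed vector $\mu$
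in the real span of $\Phi_\alpha$ which is strictly dominant for
$\Phi_M^+$, is fixed by $s_\alpha$ in type (b), and is otherwise generic.
The roots in $\Phi_\alpha$ orthogonal to $\mu$ are the real roots, except in
type (b), where they form a system of type $A_1\times A_1$. Let
$\Phi^+(c,\mu)$ be the positive system obtained from $\Phi^+(c)$ by changing
the sign of the roots in $\Phi_\alpha$ which are negative on $\mu$.

Let $y,y'\in W^M$ carry the integral roots in $\Phi^+(c,\mu)$ and
$\Phi^+(c',\mu)$, respectively, to $\Delta^+$. Then $y'=w_\Pi y$, where
$w_\Pi$ is the product of a set $\Pi$ of commuting simple reflections. This
set has $1$, $2$ and $0$ elements in types (a), (b) and (c). Put
$u=yx_c^{-1}$ and $u'=y'x_{c'}^{-1}$. Counting roots, we get
\begin{equation}
\label{fact}
x_{c'}x_c^{-1}=u'^{-1}w_\Pi u,\qquad
\ell(x_{c'}x_c^{-1})=\ell(\alpha)=\ell(u')+|\Pi|+\ell(u).
\end{equation}
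In types (a) and (b), $s_\alpha$ fixes $\mu$, and therefore $u=u'$.

\section{Categories with an action of Soergel bimodules}
\label{abstract}
\subsection{Soergel bimodules}
\label{sbim}
Let $R$ and $O$ be the rings of formal power series on $V$ and $\fa$, and
let $Q$ be the fraction field of $O$. For a simple reflection $s\in W$, put
$B_s=R\otimes_{R^s}R$. We omit tensor product signs, and write
$B_{\underline w}$ for the product of the $B_s$ along a word
$\underline w$. Let $\cH$ be the monoidal category of direct summands of
sums of such bimodules. Each $B_s$ is self-dual. The indecomposable objects
$B_w$ are indexed by $W$. The bimodule $B_{\underline w}$ contains $B_w$
once if the word is reduced, and its other summands are indexed by elements
shorter than the word \cite{so92}.

Let $R_w$ be the right module $R$, on which $f\in R$ acts from the left by
$f\circ w$. There is an exact sequence $0\to R\to B_s\to R_s\to0$. The
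composite $R_s\to B_s\to R_s$ of the projection and its dual is a nonzero
constant multiple of $\beta_s$. Let $T_s$ be the complex $R\to B_s$, with
$B_s$ in degree $0$, and let $T_w$ be the product of the $T_s$ along a
reduced word for $w$. In the homotopy category, $T_w$ is invertible and
independent of the word. Moreover, $B_sT_s\cong B_s$, and
$B_sT_w\cong T_wB_{s'}$ if $sw=ws'>w$ \cite{rouquier}.

For a set $\Pi$ of commuting simple reflections, the bimodule
$\Theta=\prod_{s\in\Pi}B_s$ is isomorphic to the algebra
$\End_{R^\Pi}(R)$. Up to a constant, its projection to $R_{w_\Pi}$ sends an
operator to its coefficient of $w_\Pi$ multiplied by
$\prod_{s\in\Pi}\beta_s$. If $\cH$ acts on a category, the algebra $\Theta$
defines a new category with objects $\Res P$, where
$\Hom(\Res P,\Res P')=\Hom(P,\Theta P')$.

\subsection{The first two axioms}
Until Section \ref{unique}, $\Gamma$ may be any subgroup of $W\cap W_\fa$.
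Let $\cP$ be an idempotent complete additive category with an action of
$\cH$, and with an object $C_c$ for each chamber. For $x\in W^M$, put
$Y(c,x)=T_{xx_c^{-1}}C_c$. This is an object of the bounded homotopy
category of $\cP$. We assume the following.
\begin{enumerate}
\item[(A1)] Every object is a summand of a sum of objects $BC_c$ with
  $B\in\cH$. We have $\End(C_c)=O$, and $f\in R$ acts on $C_c$ by the
  restriction of $f\circ x_c$ to $\fa$. Moreover, $B_sC_c=0$ for
  $\beta_s\in x_c\Phi_M$, and $C_{gc}\cong C_c$ for $g\in\Gamma$.
\item[(A2)] The $O$-module $\Hom(C_{c'},Y(c,x)[n])$ is free of rank one if
  $n=0$ and $x\in x_{c'}\Gamma$. Otherwise it is zero.
\end{enumerate}

\begin{lem}
\label{filt}
The object $B_sY(c,x)$ is zero if $sx\notin W^M$. Otherwise it is an
extension of $Y(c,x)$ and $Y(c,sx)$. For $P\in\cP$ and $B\in\cH$, the module
$\Hom(P,BY(c,x)[n])$ is free of finite rank for $n=0$, and zero for
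$n\ne0$.
\end{lem}

\begin{proof}
Put $w=xx_c^{-1}$. If $sx\notin W^M$, then $sw=ws'$ with
$\beta_{s'}\in x_c\Phi_M$, and $B_sT_wC_c\cong T_wB_{s'}C_c=0$. Otherwise,
since $B_sT_s\cong B_s$, we may assume that $sw>w$, and use the triangle
$T_w\to B_sT_w\to T_{sw}$. The last statement follows from (A2) by
adjunction.
\end{proof}

Put $A_{c'c}(B)=\Hom(C_{c'},BC_c)$. Composition gives products
$$
A_{c''c'}(B')\otimes A_{c'c}(B)\longrightarrow A_{c''c}(B'B).
$$
Since the objects of $\cH$ have duals, these functors and products
determine $\cP$ together with the action of $\cH$.

Consider the groupoid whose objects are the chambers, and whose arrows are
the triples $a=(c',g,c)$ with $g\in\Gamma$, composed by multiplying the
middle terms. We say that $a$ \emph{crosses} the walls which separate $c$
from $g^{-1}c'$. Put $v(a)=x_{c'}gx_c^{-1}$, and
$$
\Lambda_a=\Hom(C_{c'},T_{v(a)}C_c),\qquad \cE_a=\Lambda_a\otimes_OQ .
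$$

\subsection{Localization}
Let $\mathfrak q$ be a prime ideal of $O=\End(C_c)$. We can localize
bimodules on the right at its preimage in $R$. The functor
$A_{c'c}\otimes_OO_{\mathfrak q}$ extends to direct summands of the
localized bimodules, and so do the products. The exact sequence for $B_s$
splits where $\beta_s$ is invertible. Therefore, if $a$ crosses no wall
$\alpha\in\mathfrak q$, localization makes $T_{v(a)}$ isomorphic to
$R_{v(a)}$.

Take $\mathfrak q=0$. By the same induction as in \ref{filt}, each
localized $B_{\underline w}$ is a sum of bimodules $R_{xx_c^{-1}}B'$, where
$x\in W^M$ and $B'$ is a product of $B_s$ with $\beta_s\in x_c\Phi_M$.
Unless this product is empty, it annihilates $C_c$. Hence
\begin{equation}
\label{generic}
A_{c'c}(B)\otimes_OQ=\bigoplus_{a=(c',g,c)}M_a(B)\otimes_Q\cE_a ,
\end{equation}
where $M_a(B)$ is the space of morphisms $R_{v(a)}\to B$ of localized
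bimodules, modulo those which are not split injective. The spaces $M_a(B)$
do not depend on $\cP$. The products on \eqref{generic} are determined by
the tensor product of morphisms and the products
$\cE_b\otimes\cE_a\to\cE_{ba}$, which come from $R_vR_w=R_{vw}$.

For a wall $\alpha$ of $c$, let $\cH_{c,\alpha}$ be the subcategory of $\cH$
generated by the $B_s$ with $\beta_s\in x_c\Phi_\alpha$. Assume that
$s_\alpha\in\Gamma$. For $B\in\cH_{c,\alpha}$ and $c'=c$, only $g=1$ and
$g=s_\alpha$ contribute to \eqref{generic}. The \emph{sign change}
multiplies the second summand by $-1$. The remaining axioms are these.
\begin{enumerate}
\item[(A3)] If $a=(c',1,c)$ crosses only the wall $\alpha$, then
  $\Lambda_{a^{-1}}\Lambda_a=\alpha^{k(\alpha)}O$.
\item[(A4)] If $\alpha$ is a rigid wall of $c$, then $s_\alpha\in\Gamma$,
  and the sign change does not preserve the restriction of $A_{cc}$ to
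  $\cH_{c,\alpha}$.
\end{enumerate}

\subsection{Crossing one wall}
The next lemma is used to check (A3) and (A4). In the notation of
Section \ref{factor}, put $X=\Res Y(c,y)$ and $X'=\Res Y(c',y')$. If
$s_\alpha\in\Gamma$, then $u=u'$, and an isomorphism $C_{c'}\cong C_c$
induces an isomorphism $\iota:X'\to X$ which anticommutes with $\alpha$.

\begin{lem}
\label{wall}
Assume \textup{(A1)} and \textup{(A2)}. Then \textup{(A3)} and
\textup{(A4)} hold at $\alpha$ in each of the following cases.
\begin{enumerate}
\item[(i)] The wall has type \textup{(c)}, and generators of $\Hom(X',X)$
  and $\Hom(X,X')$ compose to a unit times $\alpha^{p(\alpha)}$.
\item[(ii)] The wall has type \textup{(a)} or \textup{(b)}, there is an
  $O$-linear isomorphism $n:X'\to X$, and the condition
  \begin{equation}
  \label{scalar}
  s_\alpha\in\Gamma\quad\text{and}\quad n\in O\iota+\alpha\Hom(X',X)
  \end{equation}
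  holds if and only if $\alpha$ is rigid.
\end{enumerate}
\end{lem}

\begin{proof}
Put $a=(c',1,c)$ and $F=\Hom(X',X)=\Hom(T_{u'}C_{c'},\Theta T_uC_c)$. Let
$B_{\underline z}$ occur in a nonzero degree of $T_{u'}$. By adjunction and
\ref{filt}, $\Hom(B_{\underline z}C_{c'},\Theta T_uC_c)$ is filtered by
modules $\Hom(C_{c'},T_wC_c)$. Here $w$ is obtained from $u$ by
multiplication with a subword of $w_\Pi$, and then with fewer than
$\ell(u')$ simple reflections. By (A2), a nonzero term has either
$w=v(a)$, or $s_\alpha\in\Gamma$ and $w=1$. The first is impossible by
\eqref{fact}. The second is impossible since then $u=u'$, and the
multiplication by a subword of $w_\Pi$ does not shorten $u$. It follows that
$F=\Hom(B_{\underline u'}C_{c'},\Theta T_uC_c)$.

By adjunction, the projections $B_{\underline u'^{-1}}\to T_{u'^{-1}}$ and
$\Theta\to T_{w_\Pi}$ now give a surjection $F\to\Lambda_a$. We have
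$F\otimes Q=\cE_a$ if $s_\alpha\notin\Gamma$, and
$F\otimes Q=\cE_a\oplus Q\iota$ otherwise. Let $\mathrm{pr}$ be the
projection to $\cE_a$. The formulas in Section \ref{sbim} show that
$$
\Lambda_a=\alpha^{\ell(u')+|\Pi|}\,\mathrm{pr}(F).
$$
The same holds with $c$ and $c'$ interchanged. By \eqref{fact}, this
proves (i).

In case (ii), $F\cap Qn=On$, since $\End(X)$ is finite over the normal ring
$O$. For $f\in F$, the element $\alpha f+f\alpha=2\alpha\,\mathrm{pr}(f)$
lies in $F$. Hence the free module $\mathrm{pr}(F)$ equals
$\alpha^{-\epsilon}On$, where $\epsilon=1$ if \eqref{scalar} holds and
$\epsilon=0$ otherwise. Therefore $\Lambda_{a^{-1}}\Lambda_a$ is generated
by $\alpha^{\ell(\alpha)+|\Pi|-2\epsilon}$. By assumption,
$|\Pi|-2\epsilon=p(\alpha)$. Finally, if $\epsilon=1$ and the sign change
preserved $A_{cc}$ on $\cH_{c,\alpha}$, it would preserve $F$. Then
$\alpha^{-1}n$ would lie in $F$, which is false.
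\end{proof}

\subsection{Generators}
From now on we assume (A1)--(A4).

\begin{lem}
\label{mult}
For composable arrows we have $\Lambda_b\Lambda_a=\Lambda_{ba}f$, where
$f$ is a product of linear forms which does not depend on $\cP$. If the
walls crossed by $a$ are all crossed by $ba$, then $f=1$. A generator of
$\Lambda_a$ is invertible at every prime which contains no wall crossed by
$a$.
\end{lem}

\begin{proof}
If $a$ crosses no wall, $\Lambda_a$ is generated by an isomorphism. If it
crosses one wall, the last statement follows from (A3). We prove the last
two statements together, by induction on the number of walls crossed. It
suffices to treat the case in which $a$ crosses a single wall $\alpha$,
which is also crossed by $ba$. We compare the two free modules at the
primes of height one. At $(\alpha)$ a generator of $\Lambda_b$ is
invertible. At all other such primes a generator of $\Lambda_a$ is
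invertible. In either case $\Lambda_b\Lambda_a$ and $\Lambda_{ba}$ have the
same localization, so they are equal.

If $a$ crosses only $\alpha$ and $ba$ does not cross it, we obtain
$\Lambda_b\Lambda_a=\Lambda_{ba}\Lambda_{a^{-1}}\Lambda_a
=\Lambda_{ba}\alpha^{k(\alpha)}$. The first statement follows by factoring
$a$.
\end{proof}

For each arrow $a$ crossing at most one wall, choose a reduced word for
$v(a)$, and an element $\tilde J_a\in A_{c'c}(B_{\underline{v(a)}})$ whose
image generates $\Lambda_a$.

\begin{lem}
\label{gen}
Each $A_{c'c}(B)$ is spanned by the images of products of the $\tilde J_a$
under morphisms of $\cH$.
\end{lem}

\begin{proof}
We treat $B=B_w$ by induction on $\ell(w)$. If $wx_c\notin W^M$, then
$B_wC_c=0$. Otherwise, for any reduced word, the quotient of
$A_{c'c}(B_{\underline w})$ by the images of shorter words is a quotient of
$\Hom(C_{c'},T_wC_c)$. This is zero unless $w=v(a)$ for some
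$a=(c',g,c)$. In that case, factor $a$ along a shortest sequence of
adjacent chambers. The words chosen for the factors combine to a reduced
word for $w$, and by \ref{mult} the corresponding product generates
$\Lambda_a$.
\end{proof}

Fix $c$, and let $N(B)$ be the image of $\Hom(R,B)$ in $A_{cc}(B)$. By
\eqref{generic}, it is the image of $\Hom(R,B)$ in $M_{(c,1,c)}(B)$. Hence
it does not depend on $\cP$.

\begin{lem}
\label{domain}
Let $\psi,\psi'\in N(B)$, and assume that
$\psi\psi\equiv\psi'\psi'$ modulo $\alpha N(BB)$. Then
$\psi\equiv\pm\psi'$ modulo $\alpha N(B)$.
\end{lem}

\begin{proof}
Take a reductive Lie algebra with Cartan subalgebra $V$ and root system
$\Delta$. Then $\cH$ is its category of projective functors at the trivial
infinitesimal character \cite{bg}, \cite{so92}. Let $Z$ be the generalized
Verma module induced from the tautological $O$-valued character, given by
$x_c$, of the standard parabolic subalgebra whose Levi factor has roots
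$x_c\Phi_M$. As for $C_c$, we have $\End(Z)=O$, and $B_sZ=0$ for
$\beta_s\in x_c\Phi_M$. Hence the image of $\Hom(R,B)$ in $\Hom(Z,BZ)$ is
$N(B)$.

The module $Z$ is a quotient of the deformed dominant Verma module. The
latter is projective, and evaluation on it is fully faithful on projective
functors \cite{bg}. Therefore $N(B)=\Hom(Z,BZ)$. Since $BZ$ is free over
$O$, an element of $N(B)$ is divisible by $\alpha$ if it vanishes on
$Z/\alpha Z$.

Write $B$ as a summand of the tensor product with a finite-dimensional
module $F$. For $\xi\in F^*$, the contraction $\psi_\xi$ is an operator on
$Z$ given by an element of the enveloping algebra with coefficients in $O$.
We realize $Z$ as the space of distributions supported at the origin of the
open Bruhat cell. Then $\psi_\xi$ acts on $Z/\alpha Z$ by an element of a
Weyl algebra over $O/\alpha O$, and this algebra acts faithfully. By
assumption, $\psi_\xi^2=\psi_\xi'^2$ in this algebra. Thus
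$\psi_\xi+\psi'_\xi$ and $\psi_\xi-\psi'_\xi$ anticommute. Their principal
symbols lie in a commutative domain, so one of them is zero. Since $F^*$ is
not the union of two proper subspaces, the same sign works for all $\xi$.
\end{proof}

\subsection{A uniqueness result}
\label{unique}
\begin{thm}
\label{uniq}
Assume that $\Gamma_0$ has index at most two in $\Gamma$. Let $\cP$ and
$\cP'$ satisfy \textup{(A1)--(A4)}. Then there is an equivalence
$\cP\to\cP'$ which commutes with $\cH$ and sends $C_c$ to $C'_c$.
\end{thm}

\begin{proof}
A multiplicative family of isomorphisms $\phi_a:\Lambda_a\to\Lambda'_a$
induces, by \eqref{generic}, an isomorphism $A\otimes Q\cong A'\otimes Q$
compatible with the products. We have to find a family which carries $A$
onto $A'$. By \ref{gen}, it suffices to check this on the modules which
contain the $\tilde J_a$. Such a module equals $\Lambda_a$, unless $a$
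crosses a wall $\alpha$ with $s_\alpha\in\Gamma$. In that case, composing
with an isomorphism, we may assume that $a=(c,s_\alpha,c)$.

\emph{Step 1: one wall.} Let $a=(c,s_\alpha,c)$, where $\alpha$ is a wall
of $c$, and put $B=B_{\underline{v(a)}}$. Let $J$ generate $\Lambda_a$, and
let $\phi:\Lambda_a\to\Lambda'_a$ be an isomorphism with $\phi(J)^2=J^2$. It
identifies $A_{cc}\otimes Q$ with $A'_{cc}\otimes Q$ on $\cH_{c,\alpha}$.
Call $\phi$ \emph{good} if it identifies $A_{cc}$ with $A'_{cc}$ there. We
claim that $\phi$ or $-\phi$ is good.

Let $\tilde J\in A_{cc}(B)$ lift $J$. The proof of \ref{gen} gives
$$
A_{cc}(B)=N(B)\oplus O\tilde J,\qquad
A_{cc}(B')=N(B')+\Hom(B,B')\tilde J\quad(B'\in\cH_{c,\alpha}).
$$
The element $\alpha\tilde J+\tilde J\alpha$ has image zero in $\Lambda_a$,
so it equals $2\psi$ with $\psi\in N(B)$. Thus
$\tilde J=J+\alpha^{-1}\psi$ in \eqref{generic}. Similarly
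$\tilde J'=J+\alpha^{-1}\psi'$. The components with $g=1$ of the elements
of $A_{cc}(BB)$ and $A'_{cc}(BB)$ lie in $\alpha^{-1}N(BB)$. For
$\tilde J\tilde J$ and $\tilde J'\tilde J'$ these components are
$JJ+\alpha^{-2}\psi\psi$ and $JJ+\alpha^{-2}\psi'\psi'$. By \ref{domain},
$\psi\equiv\pm\psi'$ modulo $\alpha N(B)$, which proves the claim.

Since $N(B)$ is free, goodness can be tested after localization at
$(\alpha)$. It is unchanged if $\phi$ is multiplied by a unit $h$ with
constant term $1$ and $h\,s_\alpha(h)=1$, because this amounts to
conjugation by the unit $1+h$ or its inverse.

\emph{Step 2: a central extension.} By \ref{mult}, the isomorphisms
$\Lambda_a\to\Lambda'_a$ can be multiplied, and form an extension of our
groupoid by $O^\times$. Dividing by the units with constant term $1$, we get
a central extension by $\CC^\times$. Conjugation by lifts of the arrows
$(c',1,c)$ identifies all its vertex groups with one central extension
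$\tilde\Gamma$ of $\Gamma$. The units with constant term $1$ form a uniquely
divisible group. Hence any splitting of $\tilde\Gamma$ comes from a
multiplicative family $\phi_a$.

Let $\alpha$ be a wall of $c$ with $s_\alpha\in\Gamma$. The good isomorphisms
give a nonempty subset $S(c,\alpha)$ of the two involutions in
$\tilde\Gamma$ above $s_\alpha$. Let $g\in\Gamma$, and let $c'$ be any
chamber with wall $g\alpha$. We claim that conjugation by $g$ carries
$S(c,\alpha)$ to $S(c',g\alpha)$. Replacing $g$ by $gs_\alpha$ if necessary,
we may assume that $b=(c',g,c)$ does not cross $\alpha$. Then conjugation by
$R_{v(b)}$ carries $\cH_{c,\alpha}$ to $\cH_{c',g\alpha}$. By \ref{mult}, a
generator of $\Lambda_b$ is invertible at $(\alpha)$. Conjugation by it
therefore identifies the localizations of $A_{cc}$ and $A_{c'c'}$ on these
subcategories. The same holds for $A'$, and the claim follows. In
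particular, $S(c,\alpha)$ does not depend on $c$, and we denote it by
$S(\alpha)$.

\emph{Step 3: the splitting.} Let $\Gamma_1$ be generated by the
$s_\alpha\in\Gamma$ for which $S(\alpha)$ has only one element. By (A4), it
contains $\Gamma_0$. By Step 2, these reflections have distinguished lifts
to $\tilde\Gamma$ which are involutions and are permuted by conjugation.
Hence the lifts satisfy the Coxeter relations of the reflection group
$\Gamma_1$. They generate a normal subgroup of $\tilde\Gamma$ isomorphic to
$\Gamma_1$. The quotient is a central extension of a cyclic group by
$\CC^\times$, so it splits. We obtain a splitting of $\tilde\Gamma$ which
extends the distinguished lifts. It sends each $s_\alpha\in\Gamma$ into
$S(\alpha)$, since there is no condition if $S(\alpha)$ has two elements.
The corresponding family $\phi_a$ carries $A$ onto $A'$.
\end{proof}

\section{Projective Harish-Chandra modules}
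\label{projective}
\subsection{Deformed principal series}
We identify $R$ with the completion of the center $\mathcal Z(\fg)$ of
$\mathcal U(\fg)$ at $\lambda$. Let $\hat\cA$ be the category of finitely
generated $(\mathcal U(\fg)\otimes_{\mathcal Z(\fg)}R,K)$-modules. Its
objects of finite length are the Harish-Chandra modules with generalized
infinitesimal character $\lambda$. The category $\cH$ acts on $\hat\cA$ by
projective functors. The bimodule $B_s$ is the wall-crossing functor, and
$\Res$ is translation to a weight whose singular simple roots are those of
$\Pi$ (see \cite{so92}, and \cite{vu} for nonintegral $\lambda$).

Let $I_c(\kappa)$ be the formal deformation of $\bar I_c(\kappa)$ in which
$\kappa$ is replaced by $\kappa+t$, $t\in\fa$. It is free over $O$. Its
tensor product with a finite-dimensional module is filtered by modules
$I_c(\kappa+\xi)$, where those with $\xi$ larger on $c$ come first. The
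usual proof of the translation principle \cite[Ch.~7]{green} therefore
gives two facts. First, translation to an integrally dominant $\lambda_1$
takes $I_c(x^{-1}\lambda)$ to $I_c(x^{-1}\lambda_1)$, or to zero if
$x^{-1}\lambda_1$ is singular for $\Phi_M$. Second, if $x^{-1}\beta_s$ is
positive on $c$, there is an exact sequence
\begin{equation}
\label{cross}
0\longrightarrow I_c(x^{-1}\lambda)\longrightarrow B_sI_c(x^{-1}\lambda)
\longrightarrow I_c(x^{-1}s\lambda)\longrightarrow0 .
\end{equation}
Put $C_c=I_c(x_c^{-1}\lambda)$, and let $\cP$ be the category of summands of
sums of the modules $BC_c$.

\begin{lem}
\label{proj}
The objects of $\cP$ are projective, and $Y(c,x)$ is a resolution of
$I_c(x^{-1}\lambda)$. The category $\cP$ satisfies \textup{(A1)} and
\textup{(A2)}.
\end{lem}

\begin{proof}
A translation equivalence takes $C_c$ to a module $I_c(\kappa)$, where the
real part of $\kappa$ is strictly dominant for $\Phi^+(c)$. Let $\nu$ be the
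restriction of $\kappa$ to $\fa$, and $\mathfrak n$ the nilradical defined
by $c$. By Frobenius reciprocity, for $U$ of finite length,
$\Hom(I_c(\kappa),U)$ is dual to an isotypic component of
$H_0(\mathfrak n,U\check{\ })$ with normalized exponent $-\nu$. No smaller
exponent is compatible with the infinitesimal character. An exponent of
higher homology is always larger than some exponent of $H_0$
\cite[Prop.~2.32]{hs}. Hence this functor is exact, and $I_c(\kappa)$ is
the projective cover of the Langlands quotient $L$ of $\bar I_c(\kappa)$.

Consequently, for any deformed principal series $I$ with the same
infinitesimal character, $\Hom(I_c(\kappa),I)$ is free over $O$. Its rank
is the multiplicity of $L$ in $\bar I$. The real part of $\nu$ is maximal.
By the Langlands classification, this multiplicity is therefore one if the
parameter of $\bar I$ is conjugate to $\gamma[\kappa]$ under $W_\fa$, and
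zero otherwise. Translating back, we see that
$\Hom(C_c,I_{c'}(x^{-1}\lambda))$ has rank one for $x\in x_c\Gamma$, and is
zero otherwise. In particular $\End(C_c)=O$, and the rest of (A1) is
immediate.

Axiom (A2) follows once we identify $Y(c,x)$. We use induction on the
length of $xx_c^{-1}$. Consider the map
$I_c(x^{-1}\lambda)\to B_sI_c(x^{-1}\lambda)$ induced by $R\to B_s$, in the
situation of \eqref{cross}. Its composite with the projection is zero,
since $R$ acts on the two ends through different homomorphisms to $O$.
Hence it is given by an element of
$\End(I_c(x^{-1}\lambda))=\End(Y(c,x))=O$. This element is a unit, because
the unit of adjunction for translation to the wall is nonzero on
$\bar I_c(x^{-1}\lambda)$. Thus $Y(c,sx)=T_sY(c,x)$ is a resolution of
$I_c(x^{-1}s\lambda)$.
\end{proof}

Let $\cB$ be the set of irreducible modules whose projective covers lie in
$\cP$. Let $\cA_\gamma$ be the category of Harish-Chandra modules with
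composition factors in $\cB$. The calculation in the proof shows that, for
two choices of $\gamma$, the categories $\cP$ either coincide or have no
nonzero morphisms between them. By Casselman's theorem every irreducible
module is a quotient of a principal series. Hence the category of genuine
Harish-Chandra modules with regular generalized infinitesimal characters is
the direct sum of the distinct $\cA_\gamma$. We call these its
\emph{blocks}.

\subsection{Intertwining operators}
\begin{lem}
\label{repwall}
The category $\cP$ satisfies \textup{(A3)} and \textup{(A4)}. In
particular, $\Gamma_0\subset\Gamma$.
\end{lem}

\begin{proof}
We apply \ref{wall}. In type (c), $X$ and $X'$ are $I_c(\kappa)$ and
$I_{c'}(\kappa)$ with $\kappa=y^{-1}\lambda$. The standard intertwining
operators between them are induced from the Levi subgroup. There they are
holomorphic and nonzero on functions supported in the open Bruhat cell. At
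a pole, the leading coefficient would therefore be a differential operator.
It would give a nonzero homomorphism of generalized Verma modules, so that
$s_\alpha\kappa-\kappa$ would lie in the root lattice. This is false, since
$s_\alpha\notin W$. Hence both operators are holomorphic and nonzero at
$t=0$, and generate the two modules of homomorphisms. By \eqref{planch},
their product vanishes to order $p(\alpha)$.

In types (a) and (b), the coroots of $\Pi$ are part of a basis of the coroot
lattice. So we can translate to a weight $\lambda_1$ whose singular simple
roots are those of $\Pi$. Then $X=I_c(\kappa)$ and $X'=I_{c'}(\kappa)$,
where $\kappa=y^{-1}\lambda_1$ is fixed by $s_\alpha$. By the rank one
theory of Knapp and Stein \cite{ks}, the normalized intertwining operator
$n$ is an isomorphism. By the same theory, the density $\eta$ vanishes at
$\kappa$ if and only if $s_\alpha\gamma[\kappa]\cong\gamma[\kappa]$ and the
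resulting self-intertwining operator is scalar along the wall. This is
\eqref{scalar}. By \eqref{planch}, $\eta$ vanishes at $\kappa$ if and only
if the wall is rigid.
\end{proof}

\section{Twisted sheaves}
\label{sheaves}
\subsection{Dual pairs}
Let $\Psi$ consist of $\Delta$ and the metaplectic roots with
$\langle\lambda,\beta^\vee\rangle\in\frac12\ZZ$. In type $G_2$ this is the
integral root system of $2\lambda$. In all other types it is the set of
roots with $2(\lambda,\beta)\in\ZZ$. Hence it is a root system. A real root
lies in $\Psi$ if and only if $p\ne0$ on its wall. Let $\lambda'$ be the
orthogonal projection of $\lambda$ to the span of $\Psi$.

Consider the following data: a connected reductive group $\check G$ with a
maximal torus $\check T$ with Lie algebra $V$ and roots $\Psi$; an
involution $\check\theta$ preserving $\check T$; a finite central extension
$\check K$ of an open subgroup of $\check G^{\check\theta}$; and an
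irreducible representation $\chi$ of the preimage $\check T_K$ of $\check T$
in $\check K$, whose differential is the restriction of $\lambda'$. For a
$\check\theta$-real root we define $\check m_\beta\in\check K$ as in Section
\ref{covers}. We call these data a \emph{dual pair} if the following
conditions hold.
\begin{enumerate}
\item[(D1)] $\check\theta$ acts on $V$ by $-\theta$.
\item[(D2)] A $\theta$-real root in $\Psi$ is compact for $\check\theta$ if
  $p=-1$ on its wall, and noncompact if $p=1$.
\item[(D3)] For a simple root $\beta$ of $\Phi_M^+$, the number
  $(-1)^{\langle\lambda,\beta^\vee\rangle}$ is not an eigenvalue of
  $\chi(\check m_\beta)$.
\item[(D4)] For every metaplectic real root $\beta$ of every
  $\check\theta$-stable maximal torus, the central element
  $\check m_\beta^2$ acts in $\chi$ by $-1$.
\end{enumerate}
Let $\check\Gamma$ be the group of $g\in W\cap W_\fa$ which are induced by
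elements of $\check K$ and satisfy
$g\chi\cong\chi\otimes e^{g\lambda-\lambda}$. In this section we fix a dual
pair.

\subsection{The action of Soergel bimodules}
The rational weight $\lambda'$ defines a local system of finite order on
$\check T$. For a Borel subalgebra $\fb\supset V$, we transfer it to the
abstract Cartan group by means of $\fb$. Let $D_\fb$ be the bounded
$\check K$-equivariant derived category of sheaves on the flag variety of
$\check G$ with this twist. For $x\in W$ we have $D_{x\fb}=D_\fb$. We choose
the sign of the twist so that $\chi$ defines a twisted local system on the
orbit of $\fb$. Let $\cJ_\fb\in D_\fb$ be its $*$-extension, without any
shift.

Let $\nabla_{\fb'\fb}:D_\fb\to D_{\fb'}$ be the inverse image to the variety
of pairs in the same relative position as $(\fb',\fb)$, followed by the
$*$-direct image. Let $\fb_0$ be the Borel subalgebra for which $\lambda'$
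is dominant, and put $D=D_{\fb_0}$. We use the following results of Lusztig
and Yun \cite{ly}. Here and below we suppress even shifts.
\begin{enumerate}
\item[(L1)] We have
  $\nabla_{\fb''\fb'}\nabla_{\fb'\fb}\cong\nabla_{\fb''\fb}$, unless an
  integral root separates $\fb'$ from both $\fb$ and $\fb''$. If no integral
  root separates $\fb$ from $\fb'$, the kernel of $\nabla_{\fb'\fb}$ is
  clean, and this functor is an equivalence which preserves simple objects
  up to shift.
\item[(L2)] The semisimple kernels in the neutral block of the twisted
  Hecke category form the monoidal category of graded Soergel bimodules for
  $W$, which therefore acts on $D$. There are triangles
  $\mathrm{id}[-2]\to B_s\to\nabla_{s\fb_0,\fb_0}$. After transport by (L1)
  to a Borel subalgebra for which the roots in question are simple, $B_s$
  and $\Res$ become $\pi^*\pi_*$ and $\pi_*$, where $\pi$ is the projection
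  to the corresponding partial flag variety.
\end{enumerate}

Let $\fb_c$ have the positive roots $\Phi^+(c)\cap\Psi$. For $x\in W^M$, put
$$
\cY(c,x)=\nabla_{x^{-1}\fb_0,\fb_c}\cJ_{\fb_c},\qquad \check C_c=\cY(c,x_c).
$$
The subalgebra $\fb_c$ lies in the Lie algebra of a $\check\theta$-stable
parabolic subgroup $P_c=LU_c$, where $L$ has the roots $\Phi_M$. The orbit
of $P_c$ is closed, and the orbit of $\fb_c$ is open in its preimage in the
flag variety. All these orbits have the same dimension $d_0$.

\begin{lem}
\label{clean}
The sheaf $\cJ_{\fb_c}$ is the extension by zero of its local system. It is
annihilated by the direct image $\pi_{\beta*}$ for each simple root $\beta$
of $\Phi_M^+$.
\end{lem}

\begin{proof}
A line of type $\beta$ which meets the orbit does so in $\CC^\times$. By
(D3), the local system has no cohomology there. Hence $\pi_{\beta*}$
annihilates both extensions, and also the cone of the map between them.
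Suppose that this cone is nonzero, and take an orbit of largest dimension in
its support. It is not open in the preimage of the orbit of $P_c$. So it
meets the lines of some type $\beta$ in finite sets, and $\pi_{\beta*}$ does
not annihilate the cone. This is a contradiction.
\end{proof}

\begin{lem}
\label{homs}
The graded space $\Hom^\bullet(\check C_{c'},\cY(c,x))$ is zero unless
$x\in x_{c'}\check\Gamma$. In that case it is a free $\CC[\fa]$-module with
one generator, of even degree.
\end{lem}

\begin{proof}
Put $g=x_{c'}^{-1}x$ and $\fb'=g^{-1}\fb_{c'}$. The roots $\Phi_M^+$ are
positive for $\fb'$. By (L1), our space is
$\Hom^\bullet(\cJ_{\fb_{c'}},\nabla_{\fb'\fb_c}\cJ_{\fb_c})$. Let $Z$ be the
variety of pairs in $\check K\fb_{c'}\times\check K\fb_c$ with the same
relative position as $(\fb',\fb_c)$. By \ref{clean}, our space is the
equivariant Borel--Moore homology of $Z$, with coefficients in the local
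system of homomorphisms between the two given ones. A point of $Z$ determines
a pair $(P',P)$ of $\check\theta$-stable parabolic subgroups.

Suppose that they have no common Levi subgroup. We show that the fiber of
$Z$ over $(P',P)$ contributes nothing. The image of $P'\cap P$ in the Levi
quotient of one of them, say $P'$, is a proper $\check\theta$-stable
parabolic subgroup $P_1$. Let $U_1$ be its unipotent radical. It is the image
of a subgroup of the unipotent radical of $P$. Integration with compact
supports over the second variable therefore gives a $U_1$-equivariant complex
on the flag variety of the Levi quotient of $P'$. It suffices to show that
the first sheaf has no compactly supported cohomology on any $U_1$-orbit.
Such an orbit is a Schubert cell centered at a Borel subgroup contained in
$P_1$. By \ref{clean}, integration over a Schubert cell gives the stalk at
its center, up to a shift. This stalk is zero, because a Borel subgroup in
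$P_1$ is not opposite to its image under $\check\theta$, and so is not in the
open orbit.

Suppose now that they have a common Levi subgroup. It can be chosen
$\check\theta$-stable, and the $\check\theta$-stable Levi subgroups of $P_c$
are conjugate under $U_c^{\check\theta}$. Hence $Z$ is either empty or the
orbit of $(\fb',\fb_c)$. The second case occurs if and only if $g$ is induced
by an element of $\check K$. The stabilizer is then an extension of
$\check T_K$ by a unipotent group. By Schur's lemma, it has a one-dimensional
space of invariants in the coefficients if $g\in\check\Gamma$, and none
otherwise. Since $\check T_K$ has Lie algebra $\fa$, the lemma follows.
\end{proof}

By the decomposition theorem, the objects $B\check C_c$ are semisimple. Let
$\check\cB$ be the set of simple perverse sheaves which occur in them. Let
$\check\cP$ be the category of sums of shifts of these, with the morphism
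spaces $\prod_n\Hom_D(\cF,\cF'[n])$. Then $\cH$ acts on $\check\cP$.

\subsection{Verification of the axioms}
\begin{pro}
\label{geom}
The category $\check\cP$ satisfies \textup{(A1)--(A4)} with $\check\Gamma$ in
place of $\Gamma$. In particular, $\Gamma_0\subset\check\Gamma$.
\end{pro}

\begin{proof}
Axiom (A1) follows from \ref{clean} and (L1). The first statement of
\ref{filt} holds for the $\cY(c,x)$, with the same proof. By \ref{homs}, all
spaces $\Hom^\bullet(B_{\underline w}\check C_{c'},\cY(c,x))$ are therefore
concentrated in even degrees. Hence the triangles in (L2) give short exact
sequences of these spaces. By induction, the complex $Y(c,x)$ is a projective
resolution of the functor on $\check\cP$ represented by $\cY(c,x)$. With
\ref{homs}, this proves (A2). It also shows that morphisms between the
$\cY(c,x)$, or between their direct images, induce morphisms between the
corresponding complexes.

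It remains to check the hypotheses of \ref{wall}. Let $\fb$ and $\fb'$ be
defined by $\Phi^+(c,\mu)$ and $\Phi^+(c',\mu)$. A root $\beta$ which is
positive for $\fb_c$ and negative for $\fb$ is negative on $\mu$. Then
$\check\theta\beta$ is positive on both $c$ and $\mu$. Thus each step of a
shortest path from $\fb_c$ to $\fb$ is through a complex root and raises the
dimension of the orbit. Hence $\nabla_{\fb\fb_c}\cJ_{\fb_c}=\cJ_\fb$, and
similarly for $\fb'$. Up to an equivalence as in (L1), $X$ and $X'$ are
therefore represented by $\nabla_{\fb'\fb}\cJ_\fb$ and $\cJ_{\fb'}$ in type
(c), and by $\pi_*\cJ_\fb$ and $\pi_*\cJ_{\fb'}$ in types (a) and (b). Here
$\pi$ collapses the simple roots separating $\fb$ from $\fb'$. In each case
both objects are $*$-extensions from the part lying over a single orbit in
the partial flag variety. So we can calculate on one fiber of $\pi$.

In type (c) with $p=0$ we have $\fb=\fb'$, and the two objects are equal. In
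type (c) with $p=1$, the fiber is the line of a noncompact imaginary root.
The functor $\nabla_{\fb'\fb}$ takes the skyscraper at $\fb$ to the clean
extension of the constant sheaf on its complement. The Gysin map and the
restriction map at $\fb'$ compose to the Euler class, which is a multiple of
$\alpha$. Neither map is an isomorphism. Their cones lie in the triangulated
category generated by $\check\cP$, so neither induces an isomorphism between
$X$ and $X'$. Since $\alpha$ is prime, they are both generators.

If the wall is rigid, the orbits of $\fb$ and $\fb'$ coincide and meet the
fiber in a projective line. This is the whole fiber in type (a), and the
diagonal of $\mathbb P^1\times\mathbb P^1$ in type (b). The local system is
constant along this line. Hence $\cJ_\fb\cong\cJ_{\fb'}$ and
$s_\alpha\in\check\Gamma$. The divided difference operator $\partial$ acts on
the direct image, and $n=(1-\alpha\partial)\iota$ is an $O$-linear
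isomorphism satisfying \eqref{scalar}.

In type (a) with $p=1$, the root is noncompact. Then both direct images are
given by the representation of the stabilizer induced from $\chi$, and this
provides $n$. If $s_\alpha\in\check\Gamma$, the induced representation is the
sum of two inequivalent ones, on which $n\iota^{-1}$ has opposite eigenvalues.
Both occur in the lowest degree of the functor represented by $X$, so
\eqref{scalar} fails.
\end{proof}

\subsection{The dual block}
A \emph{gallery} is a sequence of adjacent Borel subalgebras containing $V$
which starts at some $\fb_c$ and ends in $W\fb_0$. Its \emph{object} is
obtained from $\cJ_{\fb_c}$ by applying $\nabla$ at each nonintegral step and
$\pi^*\pi_*$ at each integral step. By (L1) and (L2), it equals
$B_{\underline w}\check C_c$, where $\underline w$ records the integral steps.

\begin{lem}
\label{block}
Let $\cF\in D$ be simple, with a nonzero extension in some degree to or from
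an element of $\check\cB$. Then $\cF\in\check\cB$. The least length of a
gallery whose object contains $\cF$ is $\dim\supp\cF-d_0$.
\end{lem}

\begin{proof}
The kernel of $\check K\to\check G$ acts on $\cF$ as on $\chi$. Consider a
simple twisted sheaf $\IC(\mathcal O,\tau)$ with this property. Suppose that
a simple root is complex and lowers $\mathcal O$, or is real and $\tau$ has
monodromy invariants around one of the two missing points of its line. The
calculation on that line, as in \cite[3.5]{lv}, shows that the sheaf is a
summand of the result of one step applied to a simple sheaf whose support has
dimension one less. For a nonintegral real root, the two monodromies are
$\sqrt{-1}\,\tau(\check m_\beta)^{\pm1}$ up to a common sign. By (D4),
invariants then exist.

Descending from $\cF$ as long as possible, we reach a sheaf $\mathcal C$ for
which there is no such simple root. It lies over a $\check\theta$-stable
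parabolic subgroup whose simple Levi roots are real, integral, and satisfy
(D3). The proofs of \ref{clean} and \ref{homs} apply to any such sheaf.

By adjunction and (L2), there is a nonzero extension between some
$\cJ_{\fb_{c'}}$ and the transform of $\mathcal C$ by a functor $\nabla$; for
extensions in the other direction we first apply Verdier duality. Up to $W$,
the relative position defining this functor is obtained by reversing the
descent and then going from $\fb_0$ to $\fb_{c'}$. By the proof of
\ref{homs}, the two parabolic subgroups have a common Levi subgroup and the
local systems agree. Thus $\mathcal C=\cJ_{\fb_c}$, where
$(\fb_{c'},\fb_c)$ has this relative position up to the Weyl group of
$\Phi_M$. Hence the reversed descent is a gallery, and it has the stated
length. No gallery can be shorter, since one step raises the dimension of the
support by at most one.
\end{proof}

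\section{Construction of the dual pair}
\label{dual}
\subsection{Existence}
\begin{pro}
\label{exist}
There is a dual pair with $\check\Gamma=\Gamma$. The index of $\Gamma_0$ in
$\Gamma$ is at most two.
\end{pro}

By \ref{repwall} and \ref{geom}, both $\Gamma$ and $\check\Gamma$ lie between
$\Gamma_0$ and $W\cap W_\fa$. We prove the proposition in three cases. In the
first two, $\check G$ is the product of a simply connected group with root
system $\Psi$ and a torus.

\subsection{Simply laced groups}
For $\xi$ in the root lattice we have
\begin{equation}
\label{cong}
2(\lambda,\xi+\theta\xi)\equiv(\xi,\theta\xi)\pmod2 .
\end{equation}
Both sides are additive, and the congruence is clear for real and imaginary
roots. For a complex root $\xi$, the cocharacter $\xi+\theta\xi$ defines a
loop in $G(\RR)$. If $(\xi,\theta\xi)=0$, this loop lies in the image of
$\mathrm{SL}(2,\CC)$ and is contractible. Otherwise $(\xi,\theta\xi)=1$, and
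the loop generates the fundamental group of a subgroup $\mathrm{SU}(2,1)$,
over which the cover is nontrivial. Since $\gamma$ is genuine, this proves
\eqref{cong}. In particular, $\Psi$ is $\theta$-stable.

We claim that $W\cap W_\fa=\Gamma_0$. In any $\theta$-stable subsystem of
$\Phi$, the elements of the Weyl group commuting with $\theta$ are generated
by real and imaginary reflections and the $s_\beta s_{\theta\beta}$ with
$\beta\perp\theta\beta$. Indeed, these provide the reflection in each wall of
the subsystem. Let $\Phi'$ be the set of roots with $(\beta,\theta\beta)$
even. Then $W_\fa$ lies in the Weyl group of $\Phi'$. We have $\Phi'=\Phi$
unless the restricted root system is not reduced. This happens for
$\mathfrak{su}(p,q)$ with $p>q$, $\mathfrak{so}^*(4n+2)$ and
$\mathfrak e_{6(-14)}$. There $\Phi'$ is a Levi subsystem, of type
$A_{2q-1}\times A_{p-q-1}$, $D_{2n}$ and $D_5$, respectively. Hence
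$W\cap W_\fa$ lies in the Weyl group of $\Delta\cap\Phi'$, which is
$\theta$-stable by \eqref{cong}. Its real roots are integral and metaplectic,
and its complex roots have walls of type (b). So all its walls are rigid, and
the claim follows. It remains to construct any dual pair.

Let $\check\theta$ be an automorphism of $\check G$ acting on $V$ by
$-\theta$. On the semisimple part it is given by an automorphism of the
central extension of the lattice $\ZZ\Psi$ by $\CC^\times$ with commutator
$(-1)^{(\xi,\xi')}$. It acts above the fixed sublattice by a character
$\varepsilon$. Composing with an element of $\check T$, we may assume that
$\varepsilon(\xi)=(-1)^{2(\lambda,\xi)}$. This gives (D2). The square
$\check\theta^2$ acts above $\xi$ by
$\varepsilon(\xi+\check\theta\xi)(-1)^{(\xi,\check\theta\xi)}$. This equals
$1$ by \eqref{cong}, so $\check\theta$ is an involution.

We apply Section \ref{covers} to the simple factors of $\check G$. This gives
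an extension $\check K$ of the identity component of
$\check G^{\check\theta}$ by $\{\pm1\}$ which is nontrivial over the circle of
every real or noncompact imaginary root. We claim that the loop of a
$\check\theta$-fixed $\xi\in\ZZ\Psi$ lifts to a loop if and only if
$\varepsilon(\xi)=1$. This holds for $\check\theta$-imaginary roots, and for
$\beta+\check\theta\beta$ by the argument used for \eqref{cong}. These elements
generate the fixed lattice. Indeed, its quotient by the
$\beta+\check\theta\beta$ is the component group of the maximally split Cartan
subgroup of the simply connected real group defined by $(\Psi,\theta)$, and
this is generated by the real roots \cite[Thm.~7.55]{knapp}. Hence
$\check T_K$ has an irreducible genuine representation $\chi$ with
differential $\lambda'$. Condition (D4) holds by construction, and it implies
(D3).

\subsection{Types $C_n$, $F_4$ and $G_2$}
\label{split}
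These groups are split. Put
$$
\varepsilon(\beta)=e^{2\pi i\langle\lambda,\beta^\vee\rangle}
\quad(\beta\text{ metaplectic}),\qquad
\varepsilon(\beta)=\gamma(m_\beta)e^{\pi i\langle\lambda,\beta^\vee\rangle}
\quad(\text{otherwise}).
$$
Then $p=-1$ on the wall of $\beta$ if $\varepsilon(\beta)=1$, and $p=1$ if
$\varepsilon(\beta)=-1$. We show that $\varepsilon$ extends to a character of
the weight lattice which is fixed by $\Gamma$; in type $G_2$ we need less.

In type $C_n$, let $m_j$ be the element for the root $2e_j$, formed with the
positive rotation in $\mathrm U(n)$. Then $\gamma(m_j)=i\delta_j$ with
$\delta_j=\pm1$, and $m_{e_j\pm e_l}=m_jm_l^{-1}$. We put
$\varepsilon(e_j)=\delta_je^{\pi i\lambda_j}$, where
$\lambda=\sum\lambda_je_j$. In type $F_4$, the root and weight lattices
coincide, and it suffices to check multiplicativity in rank two. For $C_2$ we
have just done so, and for a long $A_2$ it is clear. For a short $A_2$ it
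holds because the cover splits over $\mathrm{SL}(3,\RR)$. In both types the
character is equivariant in $\gamma$, and is unchanged if $\gamma$ is
multiplied by a root. Hence $\Gamma$ fixes it. By Steinberg's connectedness
theorem, the stabilizer of a character of the weight lattice is generated by
the reflections with $\varepsilon(\beta)=1$. Thus $\Gamma=\Gamma_0$.

In type $G_2$ we have $W=\Gamma_0$, and
$\varepsilon(\beta)=(-1)^{6(\lambda,\beta)}$ for $\beta\in\Psi$.

In all three types, $\varepsilon$ defines an inner involution
$\check\theta$ of $\check G$ satisfying (D1) and (D2), and (D3) is empty. The
compact roots are integral. Hence $\lambda'$ is a weight of a connected finite
cover $\check K$ of the identity component of $\check G^{\check\theta}$, and we
take $\chi=e^{\lambda'}$. The Weyl group of $\check K$ is $\Gamma_0$, so
$\check\Gamma=\Gamma_0$. By Cayley transforms, the circle of a metaplectic real
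root is conjugate to that of a noncompact metaplectic root of $\check T$. Such
a root is not integral, which gives (D4).

\subsection{Type $B_n$}
Let $G(\RR)=\mathrm{Spin}(q+2r+1,q)$. In the usual coordinates, $\fa$ is
spanned by $e_1,\dots,e_q$. The short real roots all have the same central
element $m_\beta$. So there is a $\delta\in\{0,\frac12\}$ such that, on the
wall of $e_j$, we have $p=1$ for $\lambda_j\in\delta+\ZZ$, and $p=-1$ for
$\lambda_j\in\delta+\frac12+\ZZ$. The Plancherel density of
$\mathrm{Spin}(2r+2,1)$ shows that $\lambda_l\in\delta+\ZZ$ for $l>q$. The
group $W\cap W_\fa$ is generated by integral real reflections, and these are
rigid except for the sign changes of coordinates in $\delta+\ZZ$. Hence
$\Gamma_0$ has index at most two in $W\cap W_\fa$.

Let $m$ be the number of coordinates of $\lambda$ in $\frac12\ZZ$. Then $\Psi$
is the product of $B_m$ and a system of long real roots in the other
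coordinates. We treat the second factor as in Section \ref{split}, and omit it
from the notation. For the first we take $\mathrm{SO}(2m+1)$. Its standard
representation is the orthogonal sum of a plane for each coordinate and a line
$\CC f_0$. We split it as $U_1\oplus U_2$. For $j\le q$, the $j$-th plane lies
in $U_1$ if $\lambda_j\in\delta+\ZZ$, and in $U_2$ otherwise. For $l>q$, the
$l$-th plane is spanned by unit vectors $f_l\in U_1$ and $f'_l\in U_2$.
Finally, $f_0\in U_2$. This splitting defines an involution satisfying (D1)
and (D2).

Let $K^+$ be the group of pairs in $\mathrm{Pin}(U_1)\times\mathrm{Pin}(U_2)$
with equal determinants, and put
$K^0=\mathrm{Spin}(U_1)\times\mathrm{Spin}(U_2)$. Let $z_1$ and $z_2$ be the
elements $-1$ of the two factors. For either group, we can choose $\chi$ with
differential $\lambda'$ and $\chi(z_1)=-\chi(z_2)=(-1)^{2\delta}$. A long real
root has $\check m_\beta^2=z_1z_2$, and a short root in $\Phi_M$ has
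$\check m_\beta=z_2$. This gives (D3) and (D4).

If $W\cap W_\fa=\Gamma_0$, we are done. Otherwise let $s$ be the sign change
of a coordinate $\lambda_j\in\delta+\ZZ$ with $j\le q$. It suffices to show that
$s\in\check\Gamma$ for exactly one of the groups $K^0$ and $K^+$, since we can
then choose the one for which $\check\Gamma=\Gamma$. The reflection $s$ is
induced by $n=(f_j,f_0)\in K^+$, where $f_j$ is a unit vector in the $j$-th
plane. Let $T^0\subset T^+$ be the two groups $\check T_K$. The group $T^+$ is
generated by its identity component, $z_1$, $z_2$, and the elements
$t_l=(f_l,f'_l)$ for $l>q$. We have $nt_ln^{-1}=z_1z_2t_l$. Consider conjugation
by $n$ followed by multiplication with $e^{\lambda-s\lambda}$. It fixes the
representation $\chi^0$ of $T^0$, and it multiplies the representation $\chi^+$
of $T^+$ by the determinant.

If $r=0$, then $s$ is not induced by $K^0$, and $\chi^+$ is fixed. If $r>0$,
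then $s$ is also induced by $nt_l\in K^0$. If $t_l$ fixes $\chi^0$, then $nt_l$
fixes $\chi^0$, and $n$ interchanges its two extensions to $T^+$. If $t_l$ moves
$\chi^0$, then so does $nt_l$, and $n$ fixes the induced representation
$\chi^+$. This completes the proof of \ref{exist}. \qed

\section{Proof of the analogue of Soergel's conjecture}
\subsection{Equivalence of categories}
Fix a dual pair as in \ref{exist}. Let $\mathcal L$ be the sum of the simple
sheaves in $\check\cB$, and put
$$
E=\bigoplus_{n\ge0}\Hom_D(\mathcal L,\mathcal L[n]).
$$
A right $E$-module is \emph{nilpotent} if it is finite-dimensional and
annihilated by all elements of sufficiently large degree.

\begin{thm}
\label{main}
The block $\cA_\gamma$ is equivalent to the category of nilpotent $E$-modules.
If $U$ and $U'$ correspond to $M$ and $M'$, then
$$
\Ext^p_{(\fg,K)}(U,U')\cong\Ext^p_E(M,M')
$$
for all $p$. In particular, the homological pairing on $\cA_\gamma$ is the Euler
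form of $E$.
\end{thm}

\begin{proof}
By \ref{proj}, \ref{repwall}, \ref{geom} and \ref{exist}, the categories $\cP$
and $\check\cP$ satisfy the hypotheses of \ref{uniq}. Hence they are equivalent.
Let $P$ be the sum of the indecomposable objects of $\cP$. Then $\End(P)$ is
isomorphic to the completion of $E$ with respect to its grading. Since $P$ is a
projective generator of the completed block, $\Hom(P,-)$ is the required
equivalence.

The completion over $\mathcal Z(\fg)$ of a resolution of $U$ by finitely
generated projective $(\fg,K)$-modules is a projective resolution in $\hat\cA$.
Thus the groups on the left can be calculated in $\hat\cA$. The algebra $E$ is
finite over a central polynomial ring. In the same way, the groups on the right
can be calculated over its completion.
\end{proof}

\subsection{Duality of character multiplicities}
For $L\in\cB$, let $P_L$ be its projective cover, and let
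$\check L=\IC(\mathcal O_L,\tau_L)$ be the corresponding element of
$\check\cB$. Let $I(L)$ be the standard module with Langlands quotient $L$.

\begin{thm}
\label{vogan}
Assume that $\Psi=\Phi$. For $L,L'\in\cB$, the multiplicity of $L'$ in $I(L)$
equals the total multiplicity of $\tau_L$ in the cohomology sheaves of the
restriction of $\check L'$ to $\mathcal O_L$.
\end{thm}

\begin{proof}
Each gallery defines an object $B_{\underline w}C_c$ of $\cP$. Let $d(L)$ be the
least length of a gallery whose object contains $P_L$. Since the equivalence
commutes with $\cH$, \ref{block} gives $d(L)=\dim\mathcal O_L-d_0$.

We claim that $d(L)$ is also the codimension of the support of the
Beilinson--Bernstein localization of $L$. We use the results of \cite{hmsw1} and
\cite{hmsw2}. Each Borel subalgebra in a gallery defines an exact localization
functor, at the $W$-translate of $\lambda$ which is integrally dominant for it.
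A nonintegral step changes the localization by an intertwining functor. At an
integral step we apply the wall-crossing functor. Either operation raises the
dimension of the support by at most one, and does raise it if the simple root is
transversal to the support of an irreducible module. Every orbit which is not
open has such a root. Finally, the irreducible modules in the block with full
support for one of these localizations are the quotients of the $C_c$. Since
$P_L$ is a summand of $B_{\underline w}C_c$ if and only if
$\Hom(C_c,B_{\underline w^{-1}}L)\ne0$, the claim follows.

Let $\mathcal I$ be the ideal of morphisms in $\cP$ which factor through sums of
the $P_{L''}$ with $d(L'')<d(L)$. We calculate the rank of
$\Hom(P_{L'},P_L)/\mathcal I$ over $\End(P_L)/\mathcal I$ in two ways. By the
claim, the quotient of $P_L$ by the images of these $P_{L''}$ is its largest
quotient whose support has the dimension of that of $L$. This is the
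$!$-extension of the universal deformation of the connection attached to $L$. It
is flat over its endomorphism ring, with special fiber $I(L)$. So the rank is the
multiplicity of $L'$ in $I(L)$.

On the dual side, the orbits have contracting transversal slices \cite{ms}.
Hence the simple twisted sheaves are pointwise pure. It follows that their
restrictions to orbits are sums of shifted local systems, and that restriction to
an invariant open set is surjective on $\Hom^\bullet$ between them. When a closed
orbit is removed from such an open set, a morphism in the kernel factors through
local systems on that orbit. By surjectivity, the factors lift to morphisms
through the corresponding simple sheaves, which lie in $\check\cB$ by
\ref{block}. Thus division by $\mathcal I$ is restriction to the union of the
orbits of dimension at least $\dim\mathcal O_L$. Our module is therefore the
completion of $\Hom^\bullet(\check L'|_{\mathcal O_L},\tau_L)$. Its rank is the
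total multiplicity of $\tau_L$.
\end{proof}

\end{document}
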